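\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\fp}{\mathbb F_p}
\newcommand{\cu}{\mathcal U}
\newcommand{\wm}{\widetilde M}
\newcommand{\wx}{\widetilde X}
\newcommand{\hy}{\widehat Y}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\gen}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Linking, reflection groups, circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Conner and Raymond conjectured that a closed aspherical manifold admits a circle action if its fundamental group has nontrivial center. We show that in every dimension $\ge 5$ this fails even when one may pass to a finite cover. The same construction gives counterexamples to Nielsen realization, for aspherical manifolds with centerless fundamental group, for every odd prime order and in every dimension $\ge 4$. The manifolds come from the reflection group trick. The obstruction is a linking number.
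\smallskip

\paragraph{AMS classification numbers.} Primary: 57S10, 57S17. \\
Secondary: 20F55, 20F65, 57M60.
\end{abstract}

\section*{Introduction}
This paper deals with two problems about the symmetries of a closed aspherical manifold. In each, the fundamental group predicts a group action, and one asks if the action exists. Manifolds and actions are topological, and no tameness is assumed.

The first problem concerns circle actions. If the circle acts nontrivially on a closed aspherical manifold $M$, then an orbit represents a central element of infinite order in $\pi_1(M)$. Conner and Raymond \cite{cr} conjectured the converse. In dimension $3$ this is essentially the Seifert fiber space theorem \cite{cj,gabai}. Cappell, Weinberger and Yan \cite{cwy} found counterexamples in dimensions $\ge 6$. Their examples have double covers which are homotopy equivalent to products with a circle. This left open the virtual form of the conjecture, that \emph{some finite cover} of $M$ has a circle action (cf.\ \cite{luck}), as well as the original form in dimensions $4$ and $5$. Theorem~\ref{t:circle} disproves the virtual form in all dimensions $\ge 5$.
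\begin{itemize}
\item For each $n\ge 5$ there is a closed aspherical $n$-manifold $M$ such that $\pi_1(M)$ has infinite cyclic center, but no closed manifold homotopy equivalent to a finite cover of $M$ has a nontrivial circle action.
\end{itemize}
We do not settle dimension $4$.

The second problem is that of Nielsen. Is every finite subgroup of $\operatorname{Out}(\pi_1(N))$ realized by a group of homeomorphisms of the closed aspherical manifold $N$? For surfaces it is, by Kerckhoff \cite{kerck}. In general one assumes that $\pi_1(N)$ is centerless, to avoid the algebraic obstruction of Raymond and Scott \cite{rs}. Block and Weinberger \cite{bw} gave high-dimensional counterexamples of order $2$. Both \cite{bw} and \cite{cwy} rest on Cappell's UNil groups, which are $2$-primary. For groups of odd order there are positive results when the expected fixed points are isolated \cite{dl}, and as far as I know there has been no counterexample. Theorem~\ref{t:nielsen} provides one.
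\begin{itemize}
\item For each odd prime $p$ and each $n\ge 4$ there is a closed aspherical $n$-manifold $N$ with centerless fundamental group, and an outer automorphism of order $p$, which is not induced by a periodic homeomorphism of any closed manifold homotopy equivalent to $N$. For $n=4$ the group can be taken to be word hyperbolic.
\end{itemize}

Here is the idea. By Smith theory, the components of the fixed set of a map of period $p$ carry the mod $p$ homology of certain centralizers. Distinct components are disjoint, so the centralizers have intersection number zero. We construct a $3$-manifold $Y$ with a periodic map $\tau$, and an aspherical $4$-manifold $Z$ bounded by $Y$, such that
\begin{enumerate}[(i)]
\item $\tau$ extends to a diffeomorphism of $Z$, and
\item the two fixed circles of $\tau$ have lifts to the boundary of the universal cover of $Z$ which link once.
\end{enumerate}
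The circle acts on the boundary of the mapping torus of the extension. We close up the mapping torus by reflecting across mirrors which are unions of orbits. These mirrors are not contractible, but they satisfy Davis's criterion for asphericity of corners \cite{d12}. The orbit class stays central, and the linking number in (ii) becomes an intersection number of centralizers. To make it survive in finite covers, we first attach two pieces built from Higman's group.

Several ingredients are borrowed. The use of Smith theory in the universal cover is due to Borel and to Conner--Raymond. That the embedding theory of large fixed sets can spoil equivariant rigidity is a theme of Weinberger's book \cite{wbook}. Feeding groups with few finite quotients into such constructions goes back to Mess \cite{mess}; see also \cite{bel}. The link in \S\ref{ss:link} is the braid of points moving on a figure eight (cf.\ \cite{moore}). The filling in \S\ref{ss:fill} is modeled on Levine's homology cobordisms for claspers which contain a loop \cite{levine}, and on the exchange of $1$- and $2$-handles familiar from Mazur manifolds.

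\section{Basic definitions}\label{s:basic}
Throughout, $p=2r+1$ is an odd prime.

\subsection{The reflection group trick}\label{ss:trick}
Let $X$ be a compact, connected, oriented manifold with corners, and put $P=\pi_1(X)$. Suppose that $\partial X$ is a finite union of \emph{mirrors} $X_i$, $i\in I$. Each mirror is a disjoint union of codimension one faces, and a point of a corner of codimension $k$ lies in exactly $k$ mirrors. Let $W=(\zz/2)^I$. Define
\[
\cu(W,X):=(W\times X)/\sim,
\]
where $(w,x)\sim(w',x)$ if $w^{-1}w'$ lies in the subgroup spanned by those $i$ with $x\in X_i$. This is a closed manifold. It is oriented by giving $w\times X$ the sign $(-1)^{\ell(w)}$, where $\ell$ is word length.

Let $\{\wx_v\}$ be the set of components of the inverse images of the $X_i$ in the universal cover $\wx$, and let $L$ be the nerve of this family. The right-angled Coxeter group $W_L$ has an involution $s_v$ for each vertex $v$ of $L$, and $s_u$, $s_v$ commute when $u$, $v$ are adjacent. The space $\cu(W_L,\wx)$ is defined as above, and $W_L\rtimes P$ acts properly on it. There is a homomorphism $W_L\rtimes P\to W$ which kills $P$ and sends $s_v$ to the generator belonging to the mirror below $\wx_v$. Recall that $L$ is a \emph{flag complex} if each finite set of pairwise adjacent vertices spans a simplex.

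\begin{theorem}[Davis]\label{t:davis}
Suppose that $X$ is aspherical, that each nonempty intersection of the $\wx_v$ is contractible, and that $L$ is a flag complex. Then $\cu(W,X)$ is aspherical. Its universal cover is $\cu(W_L,\wx)$, and its fundamental group is the kernel of $W_L\rtimes P\to W$.
\end{theorem}

See \cite[Theorem 3.5]{d12} and its proof, or \cite[\S\S9.1, 11.1]{dbook}. (In \cite{d12} the $X_i$ are assumed to have a common point. The proof of this implication does not use that assumption.)

\subsection{Intersection numbers of subgroups}\label{ss:int}
Let $M$ be a closed, oriented, aspherical $n$-manifold with fundamental group $\pi$. For a subgroup $A\le\pi$ we identify
\[
H_*(A;\fp)=H_*(\wm/A;\fp)=H_*(M;\fp[\pi/A]).
\]
Given a second subgroup $B$, Poincar\'e duality and the cup product define a pairing
\[
H_i(A;\fp)\otimes H_{n-i}(B;\fp)\to H_0(M;\fp[\pi/A\times\pi/B])=\fp[A\backslash\pi/B].
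\]

\begin{definition}
Suppose $A\cap B=1$. For $x\in H_i(A;\fp)$ and $y\in H_{n-i}(B;\fp)$, let $\gen{x,y}\in\fp$ be the coefficient of the double coset $AB$ in the value of this pairing.
\end{definition}

Up to sign, $\gen{x,y}$ depends only on $\pi$, $A$, $B$, $x$ and $y$, and not on the manifold $M$. It has the usual geometric meaning. Represent $x$ and $y$ by cycles in $\wm/A$ and $\wm/B$, and let $\tilde x$ and $\tilde y$ be their full inverse images in $\wm$. These are locally finite cycles. Since $A\cap B=1$, their supports meet in a compact set, and $\gen{x,y}$ is the intersection number $\tilde x\cdot\tilde y$.

\subsection{Periodic maps}
Keep the notation of \S\ref{ss:int}, and let $h$ be a homeomorphism of $M$ with $h^p=1$. If $\alpha$ is a lift of $h$ to $\wm$, let $M_\alpha$ denote the image in $M$ of the fixed set $\Fix(\alpha)$.

\begin{lemma}\label{l:carry}
Suppose that $\alpha^p=1$ and that $A\le\pi$ commutes with $\alpha$. Let $\Omega$ be an open neighborhood of $M_\alpha$. Then every class in $H_*(A;\fp)$ is represented by a cycle in $\wm/A$ which projects into $\Omega$.
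\end{lemma}

\begin{proof}
Use sheaf cohomology with coefficients in $\fp$. For manifolds it agrees with singular cohomology. Since $\wm$ is contractible and finite dimensional, $\Fix(\alpha)$ is nonempty and acyclic by Smith's theorem \cite[III.7]{bredon}. The group $A$ acts freely and properly on both $\Fix(\alpha)$ and $\wm$. By the Cartan--Leray spectral sequence \cite[Ch.~V]{tohoku}, the restriction $H^*(\wm/A)\to H^*(\Fix(\alpha)/A)$ is an isomorphism. It factors through $H^*(\Omega_A)$, where $\Omega_A$ is the inverse image of $\Omega$ in $\wm/A$. So $H^*(\wm/A)\to H^*(\Omega_A)$ is injective. Dually, $H_*(\Omega_A)\to H_*(\wm/A)$ is onto.
\end{proof}

\begin{proposition}\label{p:obstruction}
Let $\alpha$ and $\beta$ be lifts of $h$ with $\alpha^p=\beta^p=1$.
\begin{enumerate}[\upshape (a)]
\item If $\alpha$ commutes with $\pi$, then $h=1$.
\item Suppose that $\alpha$ and $\beta$ are not conjugate by an element of $\pi$. Let $A$ and $B$ be subgroups of $\pi$ which commute with $\alpha$ and $\beta$, respectively, with $A\cap B=1$. Then $\gen{x,y}=0$ for all $x\in H_i(A;\fp)$ and $y\in H_{n-i}(B;\fp)$.
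\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Lemma~\ref{l:carry}, every open neighborhood of $M_\alpha$ carries the fundamental class of $M$. The complement of a point does not. So $M_\alpha=M$.

(b) Each point of $\wm$ lying over $\Fix(h)$ is fixed by exactly one lift of $h$, and this lift is a locally constant function of the point. Hence the sets $M_\gamma$, one for each $\pi$-conjugacy class of lifts $\gamma$, partition the compact set $\Fix(h)$ into relatively open sets. In particular, $M_\alpha$ and $M_\beta$ are compact and disjoint. By Lemma~\ref{l:carry}, $x$ and $y$ have representatives whose images in $M$ are disjoint.
\end{proof}

\section{Chambers}\label{s:chambers}

\subsection{A periodic link}\label{ss:link}
Write $D^4=D^2\times D^2$ and $S^3=\partial D^4$, and put $\tau(u,v)=(e^{2\pi i/p}u,v)$. The fixed set of $\tau$ in $S^3$ is the \emph{axis}, $S=0\times\partial D^2$. Let $g(t)=\frac12(\sin t,\sin 2t)$ be the figure eight curve in $D^2$. For $j\in\zz/p$ define a knot in $S^3$ by
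\[
c_j:=\{(e^{it},g(t-2\pi j/p))\mid t\in\rr\}.
\]
Then $\tau(c_j)=c_{j+1}$, and $c_j$ links $S$ once. The only double point of $g$ is $g(0)=g(\pi)$. Since $p$ is odd, the $c_j$ are disjoint.

Call a subset of $\zz/p$ \emph{short} if it is contained in a set of $r+1$ consecutive residues.

\begin{lemma}\label{l:unlink}
If $J$ is short, then $\bigcup_{j\in J}c_j$ is an unlink. In particular, any two of the $c_j$ have linking number $0$.
\end{lemma}

\begin{proof}
It suffices to treat $J=\{0,\dots,r\}$. Put $\theta_j=2\pi j/p$, so that $0\le\theta_j<\pi$. The link is the closure of the pure braid $t\mapsto(g(t-\varepsilon\theta_j))_{j\in J}$ with $\varepsilon=1$. The $r+1$ points stay distinct for $0<\varepsilon\le1$. Subtract $g(t)$, divide by $\varepsilon$ and let $\varepsilon\to0$. This is a free homotopy, in the configuration space of the plane, to the loop $t\mapsto(-\theta_jg'(t))_{j\in J}$. The vector $g'(t)$ runs back and forth along an arc of a parabola which misses the origin. So this loop is null-homotopic and the braid is trivial. The last sentence holds because every two-element set is short.
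\end{proof}

\subsection{The splice}\label{ss:splice}
Choose disjoint tubular neighborhoods $\nu_j$ of the $c_j$ which miss $S$ and are permuted by $\tau$. Parametrize them equivariantly by $S^1\times D^2$, using the zero framing. Let $\mu_j$ and $\lambda_j$ be the meridian and longitude on $\partial\nu_j$, and let $E$ be the exterior of the link. By Lemma~\ref{l:unlink}, $\lambda_j$ is null-homologous in $E$.

Take a second copy of all of this and mark it with primes. Define
\[
Y:=E\cup E',
\]
where $\partial\nu_j$ is glued to $\partial\nu'_j$ by interchanging the two circle factors. Thus $\mu_j=\lambda'_j$ and $\lambda_j=\mu'_j$. Then $Y$ is a closed oriented $3$-manifold, and $\tau$ acts on it with fixed set $S\sqcup S'$.

The graph $\Theta$ dual to the decomposition has two vertices and $p$ edges. Let $F=\pi_1(\Theta)$, and let $\hy$ be the corresponding $F$-cover of $Y$. It is a tree of copies of $E$ and $E'$. Choose two adjacent copies, and continue to call them $E$, $E'$ and their axes $S$, $S'$.

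\begin{lemma}\label{l:linking}
In $\hy$, the circle $S$ bounds a $2$-chain whose intersection number with $S'$ is $\pm1$.
\end{lemma}

\begin{proof}
In $E$, the axis is homologous to $\pm\sum_j\mu_j$. Each $\mu_j$ is a longitude of a neighboring copy of $E'$, and bounds a $2$-chain there. That chain has intersection number $\pm1$ with the axis of the same copy, because the longitude links the axis once. The $p$ neighboring copies are distinct, and exactly one of them contains $S'$.
\end{proof}

\subsection{An aspherical filling}\label{ss:fill}
An unlink in $S^3$ bounds a \emph{trivial disk system} in $D^4$, obtained by pushing in disjoint spanning disks. It is unique up to isotopy rel boundary \cite{liv}. For $J$ short, let $V_J$ be the exterior of the trivial disk system of $\bigcup_{j\in J}c_j$. Then $V_J$ is homotopy equivalent to a wedge of circles. Its fundamental group is the group of this unlink, and $\{\mu_j\}_{j\in J}$ is a basis for $H_1(V_J)$. Its boundary is the union of $E$ and $p$ solid tori. The curve which bounds a disk in the $j$th solid torus is $\lambda_j$ if $j\in J$, and $\mu_j$ if $j\notin J$.

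Suppose $J$ consists of $r$ or of $r+1$ consecutive residues. Then both $J$ and its complement $J^c$ are short. For each $j$, the gluing $\partial\nu_j\to\partial\nu'_j$ extends to a diffeomorphism between the $j$th solid tori of $V_J$ and $V'_{J^c}$. Gluing along these solid tori gives a smooth $4$-manifold
\[
Z_J:=V_J\cup V'_{J^c},\qquad\text{with }\partial Z_J=Y.
\]
Put $Z:=Z_{\{0,\dots,r\}}$.

\begin{lemma}\label{l:Z}
$Z$ is aspherical and the natural map $\pi_1(Z)\to F$ is an isomorphism. Hence, the boundary of the universal cover of $Z$ is $\hy$.
\end{lemma}

\begin{proof}
Let $J=\{0,\dots,r\}$. Suppose that $K\subset J$, that $j\notin J$ and that $K\cup\{j\}$ is short. Killing the $\mu_i$ with $i\in J-K$ turns $\pi_1(V_J)$ into the group of the sublink indexed by $K$. By Lemma~\ref{l:unlink}, $\lambda_j$ is trivial in that group. The same holds with primes.

We use this to show, in the order listed, that the loops
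\[
\mu_0,\ \mu'_{r+1},\ \mu_1,\ \mu'_{r+2},\ \dots,\ \mu'_{2r},\ \mu_r
\]
are null-homotopic in $Z$. When we reach $\mu_t=\lambda'_t$, the primed meridians not yet killed have indices $r+1+t,\dots,2r$. Together with $t\equiv 2r+1+t$ these form a short set, so $\lambda'_t$ dies. When we reach $\mu'_{r+1+t}=\lambda_{r+1+t}$, the unprimed meridians not yet killed have indices $t+1,\dots,r$. Together with $r+1+t$ these form a short set, so $\lambda_{r+1+t}$ dies. Thus $\pi_1(V_J)$ and $\pi_1(V'_{J^c})$ map trivially to $\pi_1(Z)$. By van Kampen's theorem, $\pi_1(Z)=F$.

The universal cover of $Z$ is therefore a tree of copies of $V_J$ and $V'_{J^c}$, glued along solid tori. The core of each solid torus is a basis element of $H_1$ on one side and is null-homologous on the other. Each basis element occurs once. By the Mayer--Vietoris sequence, the universal cover is acyclic, and so is contractible.
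\end{proof}

Since $\pi_1(Y)\to\pi_1(Z)$ is onto, $Z$ is orientable.

\begin{lemma}\label{l:extend}
The map $\tau:Y\to Y$ extends to a diffeomorphism $f:Z\to Z$.
\end{lemma}

\begin{proof}
Let $J$ consist of $r+1$ consecutive residues, let $j$ be the first or the last of them, and put $K=J-\{j\}$. We claim that $Z_J$ and $Z_K$ are diffeomorphic rel $Y$.

Glue $V_K$ to $V'_{J^c}$ along all the solid tori except the $j$th. Then add a copy of $D^2\times D^2$, identifying $\partial D^2\times D^2$ with $\nu_j$ and $D^2\times\partial D^2$ with $\nu'_j$. The result is a manifold $Z^*$ with boundary $Y$. (Attach an exterior collar to each of our manifolds, so that what follows takes place in the interior.) The disk bounded by $c_j$ in the trivial system for $J$ lies in $V_K$. Its union with $D^2\times0$ is a $2$-sphere $\Sigma$. Likewise, the disk bounded by $c'_j$ in the trivial system for $K^c$ lies in $V'_{J^c}$, and its union with $0\times D^2$ is a $2$-sphere $\Sigma'$. These spheres have trivial normal bundles and meet transversely in one point.

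Removing a tubular neighborhood of $\Sigma$ leaves $V_J$ and $V'_{J^c}$, glued along all solid tori but the $j$th. The two $j$th solid tori are the halves of the new boundary component $S^2\times S^1$, and gluing in $D^3\times S^1$ identifies them. So surgery on $\Sigma$ yields $Z_J$. In the same way, surgery on $\Sigma'$ yields $Z_K$. A regular neighborhood of $\Sigma\cup\Sigma'$ is a punctured $S^2\times S^2$, and each of the two surgeries replaces it by a $4$-ball. This proves the claim.

The rotations of the two $4$-balls give a diffeomorphism $Z\to Z_{\{1,\dots,r+1\}}$ which extends $\tau$. By the claim, $Z_{\{1,\dots,r+1\}}\cong Z_{\{1,\dots,r\}}\cong Z$ rel $Y$.
\end{proof}

\subsection{Two chambers of dimension five}\label{ss:five}

\paragraph{The mapping torus.}
Let $C_0$ be the quotient of $Z\times\rr$ by $(x,t)\mapsto(f(x),t+1)$. It is a compact, oriented, aspherical $5$-manifold. On $\partial C_0$, translation in $t$ is a flow of period $p$, that is, a smooth circle action. The action is free except along two tori, where the isotropy group is $\zz/p$.

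The boundary of the universal cover $\widetilde C_0$ is $\hy\times\rr$. Let $G_0$ be the group of all lifts to $\hy$ of powers of $\tau$. Let $\bar a$ and $\bar b$ be the lifts of $\tau$ which fix $S$ and $S'$, respectively. The group $G_0$ acts on the universal cover of $\Theta$, freely on edges and with quotient an edge. So
\[
G_0=\gen{\bar a}*\gen{\bar b}\cong\zz/p*\zz/p.
\]
The group $\pi_1(C_0)$ consists of the pairs $(u,m)$ where $m\in\zz$ and $u$ is a lift of $\tau^m$. Put $a=(\bar a,1)$, $b=(\bar b,1)$ and $z=(1,p)$. Then $z$ is the class of a free orbit, it is central, and
\begin{equation}\label{e:roots}
a^p=b^p=z,\qquad \pi_1(C_0)/\gen z=G_0.
\end{equation}

\paragraph{Adding Higman's group.}
Let
\[
H=\gen{h_i,\ i\in\zz/4\mid h_{i+1}h_ih_{i+1}^{-1}=h_i^2}.
\]
This group has no nontrivial finite quotient, $h_0$ has infinite order \cite{higman}, and the presentation complex is aspherical \cite{dv}. Let $Q$ be an oriented $4$-dimensional handlebody with this complex as spine. Choose a solid torus in $\partial Q$ whose core represents $h_0$.

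The complement of the axes in $\hy$ is connected. So we can find two disjoint knots in the free part of $\partial C_0/S^1=Y/\gen\tau$ which represent the conjugacy classes of $\bar a\bar b$ and $\bar a\bar b^{-1}$ in $G_0$. Over a tubular neighborhood of either knot, $\partial C_0$ is equivariantly $(S^1\times D^2)\times S^1$. Along each of these two sets glue a copy of $Q\times S^1$ to $C_0$, using the chosen solid torus. Do this equivariantly and compatibly with the orientations. Call the result $C_1$. The circle acts smoothly on $\partial C_1$, with the same two tori of exceptional orbits.

Each gluing region is homotopy equivalent to a torus. It is $\pi_1$-injective on both sides, since $h_0$ and $\bar a\bar b^{\pm1}$ have infinite order. Hence $C_1$ is aspherical, $\pi_1(C_0)$ injects into $\pi_1(C_1)$, the element $z$ is still central, and
\[
G_1:=\pi_1(C_1)/\gen z=H*_\zz G_0*_\zz H.
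\]

\begin{lemma}\label{l:G}\hfil
\begin{enumerate}[\upshape (a)]
\item If $p\nmid j$, then $\bar a^j$ and $\bar b^j$ are not conjugate in $G_0$, nor in $G_1$.
\item Every homomorphism from $G_1$ to a finite group kills $\bar a$ and $\bar b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $G_0$, abelianize. The edge groups of $G_1$ are torsion-free, so $\bar a^j$ and $\bar b^j$ each fix just one vertex of the Bass--Serre tree, the one belonging to $G_0$. A conjugating element would fix this vertex, and so would lie in $G_0$.

(b) The homomorphism kills both copies of $H$. Hence it kills $\bar a\bar b$ and $\bar a\bar b^{-1}$, and therefore $\bar b^2$. Since $p$ is odd, it kills $\bar b$, and then $\bar a$.
\end{proof}

\section{Corners}\label{s:corners}
Fix $n\ge5$ and $\epsilon\in\{0,1\}$, and put $k=n-5$. Let
\[
X:=C_\epsilon\times T^k,\qquad P:=\pi_1(X),\qquad \bar P:=P/\gen z=G_\epsilon\times\zz^k.
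\]
The universal cover $\wx$ contains $\widetilde C_0\times\rr^k$ as a submanifold of codimension $0$.

\subsection{Invariant mirrors}\label{ss:mirrors}
The circle action on $\partial X$ lifts to a flow on $\partial\wx$, whose time $p$ map is $z$. Since $\gen z$ acts freely and properly, so does the flow. Let $q:\partial\wx\to O$ be the orbit map. It is a principal $\rr$-bundle, and hence is trivial. The group $\bar P$ acts properly, effectively and cocompactly on the manifold $O$. The map $O\to O/\bar P$ is a covering of a closed manifold, branched along a submanifold of codimension $2$. The elements $a$ and $b$ fix pointwise the disjoint submanifolds
\[
\Phi_a:=S\times\rr^k\quad\text{and}\quad\Phi_b:=S'\times\rr^k
\]
of $O$, respectively. Each of these is a component of the inverse image of the branch set.

Triangulate $O/\bar P$ smoothly, with the branch set as a full subcomplex. Lift the triangulation to $O$ and take the barycentric subdivision. We get a PL triangulation $L$ of $O$ such that
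\begin{itemize}
\item $L$ is a $\bar P$-invariant flag complex,
\item adjacent vertices lie in different $\bar P$-orbits, and
\item $\Phi_a$ and $\Phi_b$ are subcomplexes.
\end{itemize}
Only these properties of $L$ will be used.

For each vertex $v$, let $\wx_v\subset\partial\wx$ be the inverse image under $q$ of the cell dual to $v$. Let $I$ be the set of orbits of vertices. For $i\in I$, let $X_i$ be the common image in $X$ of the $\wx_v$ with $v\in i$. This makes $X$ a manifold with corners as in \S\ref{ss:trick}. The nerve of $\{\wx_v\}$ is $L$, and each nonempty intersection is the product of a dual cell with $\rr$. By Theorem~\ref{t:davis},
\[
M:=\cu(W,X)
\]
is a closed, oriented, aspherical $n$-manifold. Its fundamental group $\pi$ has finite index in $W_L\rtimes P$ and contains $P$. Since $z$ acts trivially on $L$, it is central in $\pi$.

\begin{lemma}\label{l:center}
An element of $\pi$ which commutes with a subgroup $\pi'$ of finite index lies in $\gen z$.
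\end{lemma}

\begin{proof}
Write the element as $wu$ with $w\in W_L$ and $u\in P$. Then $w$ is fixed by the action of $P\cap\pi'$ on $W_L$. So the finite set of vertices which occur in a reduced word for $w$ is invariant under $P\cap\pi'$. All orbits of this group on $L$ are infinite; hence $w=1$.

If $v$ and $v'$ are distinct nonadjacent vertices, then $s_vs_{v'}$ has infinite order, and a nontrivial power of it lies in $\pi'$. So $u$ preserves $\{v,v'\}$. Varying $v'$, we see that $u$ fixes $v$. Thus $u$ acts trivially on $O$, and $u\in\gen z$.
\end{proof}

\subsection{Two cycles}

\begin{proposition}\label{p:cycles}
Let $\pi'\le\pi$ have finite index. There are subgroups $A,B\le\pi'$ which commute with $a$ and $b$, respectively, with $A\cap B=1$, and classes $x\in H_2(A;\fp)$ and $y\in H_{n-2}(B;\fp)$, such that $\gen{x,y}=\pm1$.
\end{proposition}

\begin{proof}
We construct two relative cycles in $\widetilde C_0\times\rr^k$ and close them up by reflections. The boundary of $\widetilde C_0\times\rr^k$ is $\hy\times\rr^{k+1}$. Fix a collar on it which is lifted from $C_0$.

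Choose a closed edge path $\gamma$ in $\Phi_a$ which is homotopic in $\Phi_a$ to $S\times0$. Lift it to a loop $\gamma_0$ in $q^{-1}(\Phi_a)=S\times\rr^{k+1}$. By Lemma~\ref{l:linking}, $\gamma_0$ bounds a $2$-chain in $\hy\times\rr^{k+1}$ whose intersection number with $S'\times\rr^{k+1}$ is $\pm1$. Push this chain into the collar, keeping its boundary fixed. Call the result $D$.

The abelian group $R=\gen b\times\zz^k$ acts freely on $q^{-1}(\Phi_b)=S'\times\rr^{k+1}$, with quotient $S'\times T^{k+1}$. The space $(\widetilde C_0\times\rr^k)/R$ is aspherical, and $S'$ is null-homotopic in it. So the inclusion of $S'\times T^{k+1}$ extends to a map of $D^2\times T^{k+1}$. We may assume that this map is a product over the collar and that the rest of its image misses the collar. Lifting a relative fundamental cycle gives an $R$-invariant, locally finite $(n-2)$-chain $\Delta$ with boundary $S'\times\rr^{k+1}$. By construction,
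\begin{equation}\label{e:one}
D\cdot\Delta=\pm1.
\end{equation}
The chain $D$ meets $\partial\wx$ only in $\gamma_0$, and $\Delta$ meets it only in $q^{-1}(\Phi_b)$. These two sets are disjoint.

Let $W_a$ and $W_b$ be the subgroups of $W_L$ generated by the vertices of $\gamma$ and of $\Phi_b$, respectively. The generating sets are disjoint, so $W_a\cap W_b=1$. Any subcomplex of $L$ is covered by the cells dual to its own vertices. So we can choose our chains so that each simplex of $\partial D$ is fixed pointwise by a generator of $W_a$, and each simplex of $\partial\Delta$ by a generator of $W_b$. In $\wm=\cu(W_L,\wx)$, put
\[
\tilde x:=\sum_{w\in W_a}(-1)^{\ell(w)}wD,\qquad
\tilde y:=\sum_{w\in W_b}(-1)^{\ell(w)}w\Delta.
\]
These are locally finite cycles: if a boundary simplex $\sigma$ is fixed by the generator $s$, then the terms $w\sigma$ and $ws\sigma$ cancel. Put
\[
A:=W_a\cap\pi',\qquad B:=(W_b\rtimes R)\cap\pi'.
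\]
Then $A\cap B=1$. Since $a$ fixes $\Phi_a$ and $b$ fixes $\Phi_b$, the group $A$ commutes with $a$, and $B$ commutes with $b$. The $W_L$-component of an element of $\pi$ has even length. So $\tilde x$ is $A$-invariant and $\tilde y$ is $B$-invariant. As $\pi'$ has finite index, each has finitely many orbits of simplices. They therefore define classes $x$ and $y$.

The folding map $\wm\to\wx$ sends $wD$ to $D$ and $w'\Delta$ to $\Delta$. So a common point of $wD$ and $w'\Delta$ lies in the interior of a chamber. This forces $w=w'$, and hence $w=w'=1$. By \eqref{e:one}, $\tilde x\cdot\tilde y=\pm1$.
\end{proof}

\section{Closed aspherical manifolds}\label{s:closed}

\subsection{When is there a circle action?}
We keep the notation of \S\ref{s:corners}.

\begin{proposition}\label{p:main}
Let $\pi'\le\pi$ be a subgroup of finite index such that $a$ and $b$ lie in $\pi'\gen z$. Let $M'$ be any closed aspherical manifold with fundamental group $\pi'$. If a homeomorphism $h$ of $M'$ is homotopic to the identity and $h^p=1$, then $h=1$. In particular, $M'$ has no nontrivial circle action.
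\end{proposition}

\begin{proof}
Write $\pi'\cap\gen z=\gen{z^m}$ with $m>0$. By hypothesis, $az^i\in\pi'$ for some $i$. By \eqref{e:roots}, its $p$th power is $z^{1+pi}$. So $m$ divides $1+pi$, and hence $p\nmid m$. Also $a^m=(az^i)^mz^{-im}\in\pi'$, and likewise $b^m\in\pi'$.

Since $h$ is homotopic to the identity, it has a lift $\tilde h$ which commutes with $\pi'$. Then $\tilde h^p$ is a central element of $\pi'$. By Lemma~\ref{l:center}, $\tilde h^p=z^j$ for some multiple $j$ of $m$.

Suppose $p\nmid j$. Put $\alpha=\tilde ha^{-j}$ and $\beta=\tilde hb^{-j}$. These are lifts of $h$, and $\alpha^p=\beta^p=1$ by \eqref{e:roots}. If they were conjugate by an element of $\pi'$, then so would be $a^j$ and $b^j$. Applying the projection $\pi\to P\to G_\epsilon$, this would contradict Lemma~\ref{l:G}\,(a). The subgroups $A$ and $B$ of Proposition~\ref{p:cycles} commute with $\alpha$ and $\beta$, respectively. By Proposition~\ref{p:obstruction}\,(b), applied to $M'$, we get $\gen{x,y}=0$. This contradicts Proposition~\ref{p:cycles}.

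So $p$ divides $j$. Since $p\nmid m$, we have $z^{j/p}\in\pi'$. Then $\alpha=\tilde hz^{-j/p}$ is a lift of $h$ which commutes with $\pi'$, and $\alpha^p=1$. By Proposition~\ref{p:obstruction}\,(a), $h=1$.

Finally, a nontrivial circle action becomes effective after dividing by its kernel. It then contains a homeomorphism of order $p$ which is homotopic to the identity.
\end{proof}

\begin{theorem}\label{t:circle}
For each $n\ge5$ there is a closed, orientable, aspherical $n$-manifold $M$ with the following properties.
\begin{enumerate}[\upshape (i)]
\item The center of $\pi_1(M)$ is infinite cyclic.
\item No closed manifold homotopy equivalent to a finite cover of $M$ admits a nontrivial continuous circle action.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\epsilon=1$. By Lemma~\ref{l:center}, the center of $\pi$ is $\gen z$. A subgroup $\pi'$ of finite index contains a normal subgroup $\pi''$ of finite index in $\pi$. The homomorphism $\pi_1(C_1)\to\pi/\pi''\gen z$ factors through $G_1$. By Lemma~\ref{l:G}\,(b), it kills $a$ and $b$. So $a,b\in\pi'\gen z$, and Proposition~\ref{p:main} applies.
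\end{proof}

\subsection{Nielsen realization}

\begin{theorem}\label{t:nielsen}
For each odd prime $p$ and each $d\ge4$ there are a closed, orientable, aspherical $d$-manifold $N$ and an automorphism $\varphi$ of $\pi_1(N)$ with the following properties.
\begin{enumerate}[\upshape (i)]
\item $\pi_1(N)$ is centerless.
\item $\varphi^p=1$, and $\varphi$ has order $p$ in $\operatorname{Out}(\pi_1(N))$.
\item The outer class of $\varphi$ is not induced by a periodic homeomorphism of any closed manifold homotopy equivalent to $N$.
\end{enumerate}
If $d=4$, then $\pi_1(N)$ can be taken to be word hyperbolic.
\end{theorem}

\begin{proof}
Take $\epsilon=0$ and $n=d+1$. Then $O=\hy\times\rr^k$. The dual cells of $L$ descend to a family of mirrors on $\partial(Z\times T^k)$, indexed by $I$. Each is invariant under $\tau\times1$, and the mirrors of $X$ are their mapping tori. Put $N:=\cu(W,Z\times T^k)$. The map $f\times1$ induces a homeomorphism of $N$ whose mapping torus is $M$. So $N$ is aspherical, and $\pi=\pi_1(N)\rtimes\gen a$. Let $\varphi$ be conjugation by $a$. Since $a^p$ is central, $\varphi^p=1$.

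An element of $\pi$ which commutes with $\pi_1(N)$ commutes with the finite index subgroup $\pi_1(N)\times\gen z$. By Lemma~\ref{l:center}, it lies in $\gen{a^p}$. Hence $\pi_1(N)$ is centerless and $\varphi$ is not inner. This proves (i) and (ii).

If a periodic homeomorphism induced the outer class of $\varphi$, then its mapping torus would be a closed aspherical manifold with fundamental group $\pi$. The suspension flow would be a nontrivial circle action. This contradicts Proposition~\ref{p:main} with $\pi'=\pi$, and proves (iii).

Now suppose $d=4$, so that $k=0$ and $\dim L=3$. Przytycki and \'Swi\c atkowski \cite{ps} subdivide any $3$-dimensional simplicial complex, by one fixed pattern in each simplex, into a flag complex in which every $4$-cycle has a diagonal. Apply this equivariantly to $L$. The three properties in \S\ref{ss:mirrors} are retained, so we may use the subdivision in place of $L$. The cubical Davis complex of $W_L$ then has a piecewise hyperbolic CAT($-1$) metric with finitely many shapes of cells \cite[Appendix I.6]{dbook}. So the standard presentation of $W_L$ satisfies a linear isoperimetric inequality.

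The group $\pi_1(N)$ has finite index in $W_L\rtimes F$. Since $F$ acts freely and cocompactly on $L$, the group $W_L\rtimes F$ has a finite presentation relative to $F$. There is one involution for each $F$-orbit of vertices, and one commutator for each $F$-orbit of edges. A word of relative length $\ell$ which represents the identity equals, in the free product of $F$ with these involutions, a word of length $\le\ell$ in the $s_v$. So the relative Dehn function is linear. That is, $W_L\rtimes F$ is hyperbolic relative to $F$. A group which is hyperbolic relative to a word hyperbolic subgroup is word hyperbolic \cite{osin}, and $F$ is free of finite rank.
\end{proof}

\begin{corollary}
The group $\pi_1(N)\rtimes_\varphi\zz/p$ contains the fundamental group of a closed aspherical manifold as a normal subgroup of odd prime index. It has no proper cocompact action on a contractible manifold without boundary.
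\end{corollary}

\begin{proof}
The torsion-free subgroup $\pi_1(N)$ would act freely. The quotient would be a closed manifold homotopy equivalent to $N$, and the induced action of $\zz/p$ would contradict Theorem~\ref{t:nielsen}\,(iii).
\end{proof}

\end{document}
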